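# Quantum Coresets Beyond Sensitivity Sampling

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that the quantum query complexity of constructing a coreset is governed by how small a coreset *exists*. Fix a nonnegative cost function, let $\kappa(\gamma)$ be the worst-case size of an optimal $\gamma$-coreset, and set
$$s^*(\epsilon)=\sup_{\epsilon\le\gamma<1}\frac{\gamma}{\epsilon}\,\kappa(\gamma).$$
Our results are as follows.

- **General cost functions.** An $\epsilon$-coreset of $n$ points can be found with $\widetilde O\big(\sqrt{n\,s^*(\epsilon/\Lambda)}\big)$ quantum queries, where $\Lambda=\operatorname{polylog}n$. No bound on sensitivity or dimension is assumed. This is never worse, up to logarithms, than the query bound of [Song, Woodruff and Zhang, 2025], and it can be polynomially better.
- **Spectral approximation.** The row-query complexity for a tall $n\times d$ matrix is $\widetilde\Theta\big(\sqrt n\min\{d^{1/2}\epsilon^{-1},\,d^{3/4}\epsilon^{-1/2}\}\big)$. This improves on the bound of Apers and Gribling when $\epsilon\ll d^{-1/2}$.
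- **Other applications.** We reduce the query bounds for $\ell_p$ regression, $(k,p)$-clustering and $(k,p)$-subspace approximation.
- **Lower bounds.** *Every* cost function with a point of zero cost requires $\widetilde\Omega\big(\min\{n,\sqrt{n\,s^*(\Lambda\epsilon)}\}\big)$ queries. We also answer a question of Song, Woodruff and Zhang on the $\epsilon$-dependence at small total sensitivity.

## 1 Introduction

Let $A=(a_1,\dots,a_n)$ be a list of points from a domain $\mathcal U$, let $X$ be a universe, and let $\mathrm{cost}:\mathcal U\times X\to\mathbb R_{\ge0}$. An *$\epsilon$-coreset* is a sublist with weights $w_i\ge0$ such that $\sum_iw_i\,\mathrm{cost}(a_i,x)=(1\pm\epsilon)\sum_{i=1}^n\mathrm{cost}(a_i,x)$ for every $x\in X$. We ask how many quantum queries to $A$ are needed to write one down.

The standard construction samples each point in proportion to its *sensitivity*, the largest share of the total cost that it can carry [LS10, FL11]. If the sensitivities sum to at most $S$ and the associated range space has dimension $D$, then $s=\widetilde O(SD/\epsilon^2)$ samples suffice. Song, Woodruff and Zhang [SWZ25, Theorem 1.1] draw such a sample with $\widetilde O(\sqrt{ns})$ quantum queries. Their theorem extends algorithms for graphs [AdW22] and matrices [AG23], and Liu and Ji [LJ25] give a related algorithm for generalized linear models. The generic lower bound in [SWZ25] is $\Omega(\sqrt{nS/\epsilon})$, and the authors ask whether their factor $\epsilon^{-1}$ is needed when $S=o(\epsilon^{-2})$.

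All of these algorithms pay for the size of a random sample. Much smaller coresets often exist, by discrepancy theory or Carathéodory's theorem, but those constructions inspect the entire input. Can a quantum algorithm benefit from the mere existence of a small coreset? We prove that it always can.

Let $\kappa(\gamma)$ be the least integer such that every list of at most $n$ points has a $\gamma$-coreset with at most $\kappa(\gamma)$ points, and define $s^*$ as in the abstract. A *null point* is a point of cost zero for every $x$, such as a zero row in regression.

**Theorem 1.1** (Informal version of Theorems B.8 and D.2). *There is $\Lambda=\operatorname{polylog}n$ such that the following holds for every cost function. A quantum algorithm outputs, with high probability, an $\epsilon$-coreset of size $\widetilde O(s^*(\epsilon/\Lambda))$ using*
$$\widetilde O\Big(\sqrt{n\,s^*(\epsilon/\Lambda)}\Big)$$
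*queries. If there is a null point and $\epsilon<1/\Lambda$, then every quantum algorithm that outputs an $\epsilon$-coreset makes $\widetilde\Omega\big(\min\{n,\sqrt{n\,s^*(\Lambda\epsilon)}\}\big)$ queries.*

The bounds agree up to polylogarithmic factors in the query count and in the accuracy. Substituting $\kappa(\gamma)=\widetilde O(SD/\gamma^2)$ recovers the query bound of [SWZ25]. Substituting other known size bounds gives Table 1.

**Table 1.** Query complexities, without logarithmic factors and factors depending only on $p$ or on a constant $D$. The previous bounds are those stated in [SWZ25]. The one for spectral approximation is due to [AG23], and the one marked † assumes a flatness condition on the input.

| Problem | Previous | Ours |
|---|---|---|
| Any cost function | $\sqrt{nSD}\,\epsilon^{-1}$ | $\sqrt{n\,s^*(\epsilon/\Lambda)}$ |
| Constant dimension $D$ | $\sqrt{nS}\,\epsilon^{-1}$ | $\sqrt n\min\{\sqrt S\epsilon^{-1},(S/\epsilon)^{D/(D+1)}\}$ |
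| Spectral approximation | $\sqrt{nd}\,\epsilon^{-1}$ | $\sqrt n\min\{\sqrt d\,\epsilon^{-1},d^{3/4}\epsilon^{-1/2}\}$ |
| $\ell_p$ regression, $p>2$ | $\sqrt n\,d^{p/4}(\epsilon^{-1}+\sqrt d)$ | $\sqrt n\,d^{p/4}\epsilon^{-1}$ |
| $(k,p)$-clustering | $\sqrt n\,(k+k^{\frac{p+1}{p+2}}\epsilon^{-1})$ | $\sqrt n\,k^{\frac{p+1}{p+2}}\epsilon^{-1}$ |
| Subspace, $1\le p<2$ | $n^{1-p/4}k^{p/4}\epsilon^{-1}$ † | $\sqrt{nk}\,\epsilon^{-2/p}$ |
| Subspace, $p>2$ | $n^{1-1/p}\sqrt k\,\epsilon^{-2/p}$ | $\sqrt n\,k^{p/4}\epsilon^{-p/2}$ |

Theorem 1.1 is a statement about queries. Between queries, the algorithm solves optimization problems on small lists of points, and we do not claim that these are efficiently solvable for an arbitrary cost function. Given the sensitivity oracle of [SWZ25], the saving carries over to the term of the running time that grows like $\sqrt n$ (Corollary B.9).

**Our contributions.**

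- We turn any existence theorem for coresets into a quantum query algorithm, and prove a corresponding lower bound for each cost function with a null point.
- We determine the query complexity of spectral approximation at high precision. The lower bound of [AdW22, AG23] applies only when $\epsilon=\Omega(d^{-1/2})$.
- We answer the question of [SWZ25]. The factor $\epsilon^{-1}$ is necessary already for $S\le3$ and dimension $O(\log(1/\epsilon))$ (Corollary D.4). It is never necessary when $S$ and the dimension are both constant (Corollary C.1).

Several ingredients come from earlier work. Our factorization lemma adapts the argument of Dadush, Nikolov, Talwar and Tomczak-Jaegermann [DNTT18], followed by a shattering step that goes back to Elton [Elt83]. Our notion of rigidity is a real-valued relative of non-redundancy, which controls classical sparsification of codes [BG25]. Shaping noise by a factorization is familiar from differential privacy [NTZ13], leave-one-out filtering from [CLM+15], and ridge reweighting from kernel quadrature [Bac17].

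On the quantum side, we build on multivariate mean estimation [Jor05, CHJ22] with the random shifts of [ACGN23]; see also [MOSZ25]. Keeping a whole sample in superposition is an idea from quantum walk search [Amb07, MNRS11]. The lower bound extends the block constructions of [XCLJ23, SWZ25].

**Roadmap.** Section 2 outlines the proof and Section 3 lists open problems. Appendix A contains preliminaries, Appendix B the algorithm, Appendix C the applications, and Appendix D the lower bounds.

**Quantum computation model.** A query maps $|i,y\rangle$ to $|i,y\oplus a_i\rangle$. Points have finite descriptions, so $\mathcal U$ is finite, but no bound depends on $|\mathcal U|$ or $|X|$. The cost function is known. The output lists the coreset points themselves together with their weights.

## 2 Technical Overview

The algorithm draws a sample that is too small to be a coreset, and then learns weights that make it one. Let $m$ be roughly $s^*(\epsilon/\Lambda)$. A round handles at least half of the remaining points using $\widetilde O(m)$ preparations of uniform superpositions, each costing $\widetilde O(\sqrt{n/m})$ queries. Once at most $m$ points remain, Grover search finds them all.

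### 2.1 From Small Coresets to a Factorization

Call a list *rigid* if every substantial change of its weights changes some cost noticeably. Long rigid lists cannot exist if all lists have small coresets. We deduce that $98\%$ of any $m$ points can be represented by Euclidean unit vectors in such a way that standard Gaussian noise barely changes any cost.

The difficulty is that a sublist's rigidity is measured against its own cost, whereas the noise is measured against the cost of all $m$ points. We handle this by extracting many disjoint candidate sublists and averaging over them.

### 2.2 Filtering and Reweighting

The exceptional $2\%$ depend on the sample. A leave-one-out test turns them into a fixed set that can be postponed to the next round. For independent samples $R,R',T$ of accepted points, the cost of $T$ is then close to the cost of $R'$ plus a combination of the points of $R$ with coefficients $z(T)\in[-\frac12,\frac12]^m$. Averaging over $T$ shows that $\mathbb E\,z(T)$ supplies the weights we need.

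### 2.3 Estimating the Weights

The vector $z(T)$ depends nonlinearly on $m$ points. Estimating its mean takes $\widetilde O(\sqrt m)$ reflections about the superposition over $T$, so a direct implementation uses $m^{3/2}$ preparations. However, this superposition is a product of $m$ identical states. Grover search over the $m$ factors reflects about it with $\widetilde O(\sqrt m)$ preparations, which brings the total down to $\widetilde O(m)$.

### 2.4 Optimality of the Framework

Given a $\gamma$-rigid list of $k$ points, we hide about $\gamma/\epsilon$ copies of each point among null points. An $\epsilon$-coreset reveals almost all of the multiplicities exactly, which costs $\Omega(\sqrt{nk\gamma/\epsilon})$ queries. Conversely, our algorithm shows that small coresets exist when there are no long rigid lists.

## 3 Conclusion

Optimal coreset sizes determine the quantum query complexity of coreset construction, up to polylogarithmic factors in the count and the accuracy. Two questions remain open.

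- **Running time.** For which cost functions can all steps between queries be carried out in polynomial time and with few qubits?
- **Loss in accuracy.** Can the factor $\Lambda$ inside $s^*$ be replaced by a constant? We have not optimized its exponent.

## A Preliminaries

### A.1 Notation

Write $v_a=\mathrm{cost}(a,\cdot)$, a function on $X$, and assume that some $v_a$ is nonzero. Inequalities between functions are pointwise. For a list $R$, let $v_R=\sum_{a\in R}v_a$ and
$$\|f\|_R=\inf\{t\ge0:|f|\le t\,v_R\}.$$
Enlarging $R$ can only decrease this norm. The symbol $\cup$ between lists means concatenation.

We identify $P\subseteq[n]$ with its list of points and put $\mu_P=v_P/|P|$. The notation $R\sim P^q$ means $q$ independent uniform samples from $P$. The letter $g$ denotes a standard Gaussian vector, and $N^*$ is the dual of a norm $N$.

For a failure probability $\delta\le1/3$, let $L=\lceil C_0\ln(n/\delta)\rceil$ with $C_0$ a large absolute constant. The notation $\widetilde O$ hides polylogarithmic factors. An event holds *with high probability* (w.h.p.) if it fails with probability $(nL)^{O(1)}e^{-\Omega(L)}$. Implicit constants in error bounds do not depend on $C_0$.

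### A.2 Rigidity and Factorization

**Definition A.1** (Rigidity). A list $J=(b_1,\dots,b_k)$ is *$\gamma$-rigid* if
$$\Big\|\sum_jz_jv_{b_j}\Big\|_J\ge\frac\gamma k\|z\|_1\qquad\text{for all }z\in\mathbb R^k.$$
For $\eta\in(0,1]$, let $\mathrm{rig}(\eta)$ be the supremum of $\gamma k/\eta$ over all $\gamma$-rigid lists of length $k\le n$ with $\gamma\ge\eta$.

Taking $z=\mathbf 1$ shows that $\gamma\le1$. A single non-null point is $1$-rigid, so $\mathrm{rig}(\eta)\ge1/\eta$. The function $\eta\,\mathrm{rig}(\eta)$ is nonincreasing, and a rigid list has no repeated points.

**Lemma A.2.** $\mathrm{rig}(\eta)\le2s^*(\eta/3)$.

*Proof.* Let $J$ be $\gamma$-rigid of length $k$. If weights $w$ have support at most $k/2$, then $\|\mathbf 1-w\|_1\ge k/2$, so their error is at least $\gamma/2$. Hence $k\le2\kappa(\gamma/3)$. Multiply by $\gamma/\eta$. ∎

**Definition A.3** (Factorization). A list $Q$ is *$\Delta$-factorable over* a list $W$ if there are a linear map $U$ from a Euclidean space to functions on $X$, and vectors $\phi_a$ for $a\in Q$, such that
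$$U\phi_a=v_a,\qquad\|\phi_a\|_2\le1,\qquad\mathbb E\|Ug\|_W\le\Delta.$$

Restricting $U$ to the span of the $\phi_a$, we may assume that the space has dimension at most $|Q|$. By taking direct sums, a list covered by $t$ lists that are each $\Delta$-factorable over $W$ is $t\Delta$-factorable over $W$.

### A.3 Probabilistic and Geometric Tools

**Lemma A.4.** *The following are known.*

1. *(Comparison and tails [LT91, Chapters 3–4].) Let $N$ be a seminorm. Then $\mathbb EN(\Sigma^{1/2}g)$ is monotone in $\Sigma\succeq0$, and uniform signs $\sigma$ satisfy $\mathbb EN(\sigma)\le\sqrt{\pi/2}\,\mathbb EN(g)$. If $\xi$ has independent symmetric coordinates in $[-1,1]$ and $F$ is a matrix, then $\Pr[N(F\xi)>t\|F\|\,\mathbb EN(g)]\le2e^{-ct^2}$ for an absolute $c>0$.*
2. *(Pisier's inequality [Pis89, Chapter 2].) Let $N$ be a norm on $\mathbb R^q$, suppose $N(y(g))\le1$ almost surely, and set $Y=\mathbb E[y(g)g^\top]$. Then $\mathbb EN(Yg)=O(\ln 2q)$.*
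3. *(Restricted invertibility [SS12, Theorem 2].) A nonzero matrix $F$ with at most $m$ columns and $\|F\|\le1$ has at least $\max\{1,\lfloor\|F\|_F^2/4\rfloor\}$ columns whose Gram matrix is at least $\frac{\|F\|_F^2}{4m}I$. (For a single column, take the longest.)*
4. *(Sauer–Shelah.) If a family contains more than half of $\{\pm1\}^h$, it realizes every sign pattern on some set of at least $h/2$ coordinates.*
5. *(U-statistics [Hoe63].) Average a symmetric $[0,1]$-valued function over all $r$-subsets of $q$ i.i.d. samples. The average exceeds its mean by $t$ with probability at most $e^{-2\lfloor q/r\rfloor t^2}$.*
6. *(Matrix Chernoff [Tro12].) If independent positive semidefinite $q\times q$ matrices have norm at most $1/L$ and their sum has mean $I$, then the sum is at least $I/2$ except with probability $qe^{-L/8}$.*

### A.4 Quantum Primitives

**Lemma A.5.** *Suppose membership in $P\subseteq[n]$ can be tested with $O(1)$ queries. Each of the following can be done with error $e^{-L}$.*

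1. *([BHMT02].) List $P$, or find $m+1$ of its elements, with $\widetilde O(\sqrt{nm})$ queries.*
2. *([YLC14].) If $|P|\ge m/2$, implement a unitary preparing $|\psi_P\rangle=|P|^{-1/2}\sum_{i\in P}|i,a_i\rangle$, up to a global phase, with $\widetilde O(\sqrt{n/m})$ queries.*
3. *([BHMT02].) If $|P|\ge m/2$, estimate $|P|$ within a factor $1\pm\eta$ with $\widetilde O(\eta^{-1}\sqrt{n/m})$ queries.*
4. *([GSLW19].) Given a block-encoding of a Hermitian $H$, that is, a unitary with top-left block $H$, implement $e^{\mathrm itH}$ with $O(t+L)$ controlled uses of the unitary and its inverse.*

A *preparation* is one use of the unitary in item 2 or of its inverse.

## B A Quantum Filter-and-Reweight Framework for Coresets

Throughout this appendix, $\epsilon\in(0,1)$, $\eta=\epsilon/L^{12}$, and $m\ge\mathrm{rig}(\eta)$ is an integer. If $m>n$ we read the whole input, so assume $2\le1/\eta\le m\le n$.

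Consider a list $J=(b_j)$ of length at most $m$. Its best rigidity constant $\gamma$ satisfies $\gamma|J|\le\eta m$, by the choice of $m$ if $\gamma\ge\eta$ and trivially otherwise. Hence
$$\text{there is }z\ne0\text{ with}\quad\Big\|\sum_jz_jv_{b_j}\Big\|_J\le\frac{\eta m}{|J|^2}\|z\|_1.\tag{1}$$
This is the only property of the cost function that we use.

### B.1 Factorizing Most of a List

**Lemma B.1.** *Every list $R$ of $m$ points has a sublist $G(R)$ of at least $0.98m$ entries that is $L^5\eta$-factorable over $R$.*

*Proof.* Let $v_1,\dots,v_m$ be the cost functions of the entries. Put $\ell=\ln 2m$ and $\tau=\eta/m$, and define the norm
$$N(z)=\Big\|\sum_iz_iv_i\Big\|_R+\tau\|z\|_1.$$
For nonempty $G\subseteq[m]$, let
$$\Psi(G)=\min_M\ \mathbb EN(Mg)\cdot\|M^{-1}\|_F,$$
where $M$ ranges over invertible maps of $\mathbb R^G$. The minimum exists by scale invariance and compactness. Taking $M=I$ gives $\Psi([m])\le2m^{3/2}$. Since $\mathbb EN(Mg)\ge\tau\|M\|/2$, we always have $\Psi(G)\ge\tau/2\ge1/(2m^2)$.

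*Step 1: choosing the sublist.* Let $G$ minimize $\Psi(G)\exp(200\ell(m-|G|)/m)$. Comparing with $[m]$ gives $200\ell(m-|G|)/m\le3.5\ell$. Thus $|G|\ge0.98m$, and in particular $|G|\ge2$. From now on $N$ is restricted to $\mathbb R^G$.

Let $M$ attain $\Psi(G)$. After scaling and right multiplication by an orthogonal matrix, $M$ is symmetric positive definite and $\|M^{-1}\|_F^2=m$. Put $\theta=\mathbb EN(Mg)$.

Restricting $M$ to the span of $\{M^{-1}e_j:j\ne i\}$ shows that $\Psi(G\setminus\{i\})\le\theta\,(m-\|M^{-1}e_i\|_2^2)^{1/2}$. Minimality of $G$ then gives $1-\|M^{-1}e_i\|_2^2/m\ge e^{-400\ell/m}$, so
$$\|M^{-1}e_i\|_2^2\le400\ell\qquad(i\in G).\tag{2}$$
The vectors $\phi_i=M^{-1}e_i/(20\sqrt\ell)$ and the map $Uw=20\sqrt\ell\sum_i(Mw)_iv_i$ show that $G$ is $20\sqrt\ell\,\theta$-factorable over $R$. It remains to prove $\theta=O(\ell^{9/2}\eta)$.

*Step 2: a dual certificate.* Let $y(g)=\nabla N(Mg)$, which exists almost surely and satisfies $N^*(y(g))\le1$. Set $Y=\mathbb E[y(g)g^\top]$. The derivative of the logarithm of the objective at $M$ in direction $E$ is $\langle Y,E\rangle/\theta-\langle M^{-3},E\rangle/m$, and it vanishes for every $E$. Together with Pisier's inequality, this gives
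$$Y=\frac\theta mM^{-3},\qquad\mathbb EN^*(Yg)=O(\ell).\tag{3}$$

Let $\beta_1\ge\beta_2\ge\cdots$ be the eigenvalues of $M^{-1}$. Their squares sum to $m$, so $\beta_k^2\ge m/(2k\ell)$ for some $k$. Let $\Pi$ be the projection onto the top $k$ eigenvectors. Since $\Pi\preceq M^{-2}/\beta_k^2$, (2) and (3) give
$$\Pi_{ii}\le800\ell^2k/m,\qquad Y^2\succeq(\theta\beta_k^3/m)^2\,\Pi.$$

*Step 3: many disjoint well-conditioned sets.* Put $h=\max\{1,\lfloor k/8\rfloor\}\ge k/16$. While the unused columns of $\Pi$ have total squared norm at least $k/2$, restricted invertibility supplies $h$ of them with Gram matrix at least $\frac k{8m}I$. Repeating this produces disjoint sets $I_1,\dots,I_r$ whose columns have total squared norm above $k/2$. The bound on $\Pi_{ii}$ gives
$$1/r\le1600\ell^2h/m.\tag{4}$$
For each $t$, the Gaussian vector $(Yg)_{I_t}$ has covariance at least $\rho^2I$, where
$$\rho=\frac{\theta}{8k\ell^{3/2}}.\tag{5}$$

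*Step 4: measuring each set against its own cost.* On $\mathbb R^{I_t}$ define
$$N_t(z)=\frac1r\Big\|\sum_iz_iv_i\Big\|_{I_t}+\tau\|z\|_1.$$
We claim that $\frac1r\sum_tN_t^*(y_{I_t})\le3N^*(y)$ for every $y$.

Suppose $N^*(y)\le1$. The dual ball of a sum of seminorms is the sum of their dual balls. So we can write
$$y_i=\sum_x\alpha_x\frac{v_i(x)}{v_R(x)}+y_i',\qquad\sum_x|\alpha_x|\le1,\qquad\|y'\|_\infty\le2\tau.$$
Here the sum runs over finitely many $x$ with $v_R(x)>0$, and the extra $\tau$ absorbs the closure of the convex hull. Let $\pi_t=\sum_x|\alpha_x|\,v_{I_t}(x)/v_R(x)$. The sets are disjoint and costs are nonnegative, so $\sum_t\pi_t\le1$. For $z\in\mathbb R^{I_t}$,
$$\langle y,z\rangle\le\pi_t\Big\|\sum_iz_iv_i\Big\|_{I_t}+2\tau\|z\|_1\le(r\pi_t+2)N_t(z).$$
Averaging over $t$ proves the claim. By (3), some $t$ therefore satisfies $\mathbb EN_t^*((Yg)_{I_t})=O(\ell)$.

*Step 5: shattering.* For this $t$, the covariance bound and Lemma A.4(1) give $\mathbb EN_t^*(\sigma)=O(\ell/\rho)$. By Markov's inequality, two thirds of the sign vectors satisfy $N_t^*(\sigma)=O(\ell/\rho)$. They realize every pattern on some $J\subseteq I_t$ with $|J|\ge h/2$.

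Take $z\in\mathbb R^J$ from (1), and take such a $\sigma$ that agrees with the signs of $z$. Using $\|\cdot\|_{I_t}\le\|\cdot\|_J$ and (4),
$$\|z\|_1=\langle\sigma,z\rangle\le O\Big(\frac\ell\rho\Big)\Big(\frac{4\eta m}{rh^2}+\frac\eta m\Big)\|z\|_1=O\Big(\frac{\ell^3\eta}{\rho k}\Big)\|z\|_1.$$
Thus $\rho k=O(\ell^3\eta)$, and (5) gives $\theta=O(\ell^{9/2}\eta)$. ∎

### B.2 Filtering

Fix a choice of $G(R)$ for every $R$. Given a point $a$ and a list $W$ of $m-1$ points, order the $m$ entries uniformly at random. Let $\chi(a;W)$ be the probability that $G$ discards the entry $a$. This is a known function, symmetric in $W$. Put $h_P(a)=\mathbb E_{W\sim P^{m-1}}\chi(a;W)$.

The procedure **Filter**$(P)$ draws independent $W_1,\dots,W_L\sim P^{m-1}$ and defines
$$P'=\Big\{i\in P:\ \frac1L\sum_{l=1}^L\chi(a_i;W_l)\le0.2\Big\}.$$
The set $P'$ is stored implicitly, as a test on the point $a_i$. Call a pair $P'\subseteq P$ *regular* if $|P'|\ge0.8|P|$ and $h_P\le0.3$ on $P'$.

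**Lemma B.2.** *W.h.p., $P'=\mathrm{Filter}(P)$ forms a regular pair with $P$.*

*Proof.* By exchangeability and Lemma B.1, the average of $h_P$ over $P$ is at most $0.02$. So $h_P\le0.1$ on at least $80\%$ of $P$. By Hoeffding's inequality, w.h.p. the empirical average is within $0.1$ of $h_P(a_i)$ for every $i\in P$. ∎

**Lemma B.3.** *Let $P'\subseteq P$ be regular and $q\le3m$. If $Q\sim(P')^q$ and $W\sim P^{Lm}$ are independent, then w.h.p. $Q$ is $L^7\eta$-factorable over $Q\cup W$.*

*Proof.* Form $Z$ from $W$ by replacing its first $q$ entries in $P'$, or as many as there are, by successive entries of $Q$. Then $Z\sim P^{Lm}$ and $v_Z\le v_Q+v_W$. W.h.p. all of $Q$ is used.

For a position $i$ of $Z$, let $h_Z(i)$ be the average of $\chi(Z_i;\cdot)$ over all $(m-1)$-subsets of the other positions. Given $Z_i$, this is a U-statistic with mean $h_P(Z_i)$. Since $\lfloor(Lm-1)/(m-1)\rfloor\ge L$, Lemma A.4(5) shows that w.h.p. $h_Z(i)\le1/2$ at every position whose entry lies in $P'$.

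Fix such a $Z$. Let $R$ be a uniformly random ordered list of $m$ distinct positions. Each position with entry in $P'$ belongs to $G(R)$ with probability at least $1/(2L)$. Since $Lm\,e^{-L/2}<1$, some $L^2$ of the lists $G(R)$ cover all these positions. Each of them is $L^5\eta$-factorable over $Z$. ∎

### B.3 Expressing One Sample through Two Others

**Lemma B.4.** *Let $P'\subseteq P$ be regular, and draw $R,R',T\sim(P')^m$ and $W\sim P^{Lm}$ independently. Let $B$ be an $m\times m$ matrix determined by $(R,W)$, with $\|B\|_F^2\le2m$. Then w.h.p. there is $z\in\mathbb R^m$ such that*
$$\|z\|_\infty\le\frac12,\qquad\|Bz\|_2\le L\sqrt m,\qquad\Big\|v_T-v_{R'}-\sum_jz_jv_{R_j}\Big\|_{R\cup R'\cup T\cup W}\le L^9\eta.\tag{6}$$

*Proof.* Generate the samples in stages. First draw $W$ and a list $Q$ of $m$ triples. By Lemma B.3, w.h.p. $Q$ has a factorization $(U,\phi)$ with $\mathbb E\|Ug\|_{Q\cup W}\le L^7\eta$. Fix it, and put $H=\sum_{a\in Q}\phi_a\phi_a^\top$.

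Next choose $R_j$ uniformly from the $j$-th triple. Let $\Phi$ have rows $\phi_{R_j}^\top$, and let $M=\Phi^\top\Phi+LI$. Then $\mathbb EM=H/3+LI$. Normalize by $(\mathbb EM)^{-1/2}$ and treat $LI$ as $L$ deterministic summands. Matrix Chernoff gives $M\succeq\frac12\mathbb EM$ w.h.p., and hence $H\preceq6M$. The matrix $B$ is now fixed.

Finally assign the other two entries of each triple to $T_j$ and $R_j'$ at random. Then
$$\sum_j(\phi_{T_j}-\phi_{R'_j})=F\sigma$$
for uniform signs $\sigma$ and a fixed matrix $F$ with $FF^\top\preceq2H\preceq12M$. Take $z=\Phi M^{-1}F\sigma$.

The matrix $C=\Phi M^{-1}F$ satisfies $CC^\top\preceq12\,\Phi M^{-1}\Phi^\top\preceq12I$. Since $M\succeq LI$, each row of $C$ has squared norm at most $12/L$. Hoeffding's inequality gives the first condition of (6) w.h.p. Lemma A.4(1) gives the second, because $\|C\|\,\mathbb E\|Bg\|_2\le\sqrt{24m}$.

The function in the third condition equals $U(F\sigma-\Phi^\top z)=U(LM^{-1}F\sigma)$. We have $\|LM^{-1}F\|^2\le12L^2\|M^{-1}\|\le12L$. By Lemma A.4(1), its norm is w.h.p. at most $L\cdot\sqrt{12L}\cdot L^7\eta\le L^9\eta$. ∎

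The error in (6) is relative to the cost of the samples. The next lemma compares this with the true cost.

**Lemma B.5.** *If $P'\subseteq P$ is regular and $T\sim(P')^m$, then w.h.p. $v_T\le16m\mu_P$ on all of $X$.*

*Proof.* Apply Lemma B.4 with $B=0$, and put $\beta=L^9\eta\le L^{-3}$. W.h.p.,
$$(1-\beta)v_T\le(1+\beta)v_{R'}+(\tfrac12+\beta)v_R+\beta v_W.\tag{7}$$
By Markov's inequality, w.h.p. $T$ is such that (7) holds with conditional probability at least $1/2$. The right side of (7) is nonnegative and independent of $T$. Its mean is at most $4m\mu_P$, because $\mu_{P'}\le1.25\mu_P$. For such $T$, taking expectations at each $x$ gives $\frac12(1-\beta)v_T\le4m\mu_P$. ∎

### B.4 Mean Estimation for a Function of Many Samples

**Lemma B.6.** *Let $Y:\mathcal U^m\to\mathbb R^m$ be a known function with $\|Y\|_2\le b$, where $1\le b\le L^2\sqrt m$. Let $\bar Y=\mathbb E_{T\sim P^m}Y(T)$. With $\widetilde O(m+b\sqrt m)$ preparations of $|\psi_P\rangle$, one can output a vector that, under a suitable coupling, w.h.p. equals $\bar Y+\xi$, where $\xi$ has independent symmetric coordinates in $[-1,1]$.*

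*Proof.* We use polynomially many subroutines of error $e^{-L}$, so we may treat them as exact.

*Step 1: the projection onto a tensor power.* Let $|\Psi\rangle=|\psi_P\rangle^{\otimes m}$ and $\Pi=|\Psi\rangle\langle\Psi|$. Let $\Pi_j$ project the $j$-th register onto $|\psi_P\rangle$. These projections commute. Label their joint eigenspaces by $u\in\{0,1\}^m$, where $u_j=1$ means $\Pi_j=0$.

Controlled on an index $j$, swap register $j$ into a fixed location and undo the preparation there. Flip a target bit if the result is nonzero, redo the preparation, and swap back. This takes two preparations. On the eigenspace labeled $u$, it acts as a standard query to the string $u$ and leaves the $m$ registers unchanged.

Use Grover search to compute the OR of $u$, copy the answer to a flag, and uncompute. The block in which all ancillas are zero is $\Pi$. So $\Pi$ has a block-encoding using $\widetilde O(\sqrt m)$ preparations.

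*Step 2: a linear phase.* Let $K=\lceil24b\rceil$, and let $\omega$ range over $\{-\frac{K-1}2,\dots,\frac{K-1}2\}^m$. Define a diagonal operator $\Gamma$ whose entry $\Gamma(\omega,T)$ is $\langle\omega,Y(T)\rangle/(KbL)$ clipped to $[-1,1]$. It can be block-encoded without queries. Thus $H=\Pi\Gamma\Pi$ has a block-encoding using $\widetilde O(\sqrt m)$ preparations. Each $|\omega\rangle|\Psi\rangle$ is an eigenvector of $H$ with eigenvalue $\mathbb E_T\Gamma(\omega,T)$.

Prepare $|\Psi\rangle$ and the uniform superposition over $\omega$, and apply $e^{\mathrm itH}$ with $t=\pi KL/4$. This uses $\widetilde O(m+b\sqrt m)$ preparations.

For each $T$, Hoeffding's inequality shows that clipping affects at most a $2e^{-2L^2}$ fraction of the $\omega$. Unclipped entries have absolute value at most $\sqrt m$. So clipping causes a mean squared phase error of at most $2t^2m\,e^{-2L^2}$. Up to this error, the first register holds the product state
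$$K^{-m/2}\sum_\omega e^{2\pi\mathrm i\langle\omega,\varphi\rangle}|\omega\rangle,\qquad\varphi=\frac{\bar Y}{8b}\in\Big[-\frac18,\frac18\Big]^m.$$

*Step 3: symmetric errors.* In each coordinate, add an independent uniform shift to the frequency, measure in the Fourier basis, and subtract the shift. The errors in $\mathbb R/\mathbb Z$ are independent and have the symmetric density $\sin^2(\pi Ky)/(K\sin^2\pi y)$. Each has magnitude at most $1/K$ with probability at least $8/\pi^2$ [BHMT02].

Repeat Steps 2 and 3 independently $L$ times. In each coordinate, select the first estimate within circular distance $2/K$ of more than half of the estimates, or the first estimate if there is none. This rule commutes with rotations and reflections of the circle. So the selected errors remain independent and symmetric. W.h.p. they all have magnitude at most $3/K\le1/(8b)$, and conditioning on this preserves both properties. Lift the estimates to $[-\frac12,\frac12)$ and multiply by $8b$. ∎

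### B.5 The Algorithm

> **Algorithm 1.** Quantum coreset construction.
>
> **Reweight**$(R,R',W,P'')$:
> 1. Choose an $L^7\eta$-factorization $(U,\phi)$ of $R$ over $R\cup W$. Let $\Phi$ have rows $\phi_{R_j}^\top$, or let $\Phi=0$ if there is no such factorization. Set $B=(I+\Phi\Phi^\top)^{1/2}$.
> 2. For each $T\in\mathcal U^m$, let $z(T)$ be a fixed vector satisfying (6), or $0$ if there is none.
> 3. Apply Lemma B.6 to $Y(T)=LBz(T)$ and $P''$, with $b=L^2\sqrt m$, to get $\widehat Y$.
> 4. Return $\widehat z=B^{-1}\widehat Y/L$.
>
> **QCoreset**$(A)$: set $P=[n]$ and repeat at most $L$ times.
> 1. Search for $m+1$ elements of $P$. If $|P|\le m$, output its points with weight $1$ and stop.
> 2. Set $P'=\mathrm{Filter}(P)$ and $P''=\mathrm{Filter}(P')$. Compute $\widehat N=(1\pm\eta)|P''|$.
> 3. Draw $W\sim(P')^{Lm}$ and $R,R'\sim(P'')^m$.
> 4. Set $\widehat z=\mathrm{Reweight}(R,R',W,P'')$ and $\widehat z'=\mathrm{Reweight}(R',R,W,P'')$.
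> 5. Output each $R_j$ with weight $\widehat N(1+\widehat z_j)/(2m)$ and each $R'_j$ with weight $\widehat N(1+\widehat z_j')/(2m)$.
> 6. Replace $P$ by $P\setminus P''$.

We filter twice so that Lemma B.5 also applies to the reference list $W$.

**Lemma B.7.** *Suppose $P'\subseteq P$ and $P''\subseteq P'$ are regular. Then w.h.p. $\|\widehat z\|_\infty\le1$ and*
$$\Big|v_{R'}+\sum_j\widehat z_jv_{R_j}-m\mu_{P''}\Big|\le O(L^{10}\eta)\,m\mu_P.$$

*Proof.* Regularity gives $\mu_{P'}\le1.25\mu_P$ and $\mu_{P''}\le2\mu_P$. Apply Lemma B.5 to $R$, to $R'$, and to the $L$ blocks of length $m$ in $W$. W.h.p.,
$$v_R+v_{R'}+v_W\le O(Lm)\,\mu_P.\tag{8}$$
By Lemma B.3 for the pair $P''\subseteq P'$, the factorization in step 1 exists w.h.p. In all cases $B$ depends only on $(R,W)$, and $\|B\|_F^2\le2m$.

*The mean of $z(T)$.* By Lemma B.4 and Markov's inequality, w.h.p. $(R,R',W)$ is such that (6) has no solution for at most an $n^{-3}$ fraction of $T\in(P'')^m$. For those $T$, use $|v_T-v_{R'}|\le2mn\mu_P$. Let $\bar z=\mathbb Ez(T)$. Then $\|\bar z\|_\infty\le1/2$, and averaging over $T$ gives
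$$\Big|m\mu_{P''}-v_{R'}-\sum_j\bar z_jv_{R_j}\Big|\le L^9\eta\,(v_R+v_{R'}+v_W+m\mu_{P''})+\frac{2m}{n^2}\mu_P.$$
By (8) and $\eta\ge1/n$, this is $O(L^{10}\eta)\,m\mu_P$.

*The estimation error.* By Lemma B.6, w.h.p. $\widehat z-\bar z=B^{-1}\xi/L$. Since $\|B^{-1}\|\le1$, Lemma A.4(1) gives $\|\widehat z-\bar z\|_\infty\le1/2$ w.h.p. Moreover,
$$\sum_j(\widehat z_j-\bar z_j)v_{R_j}=\frac1LU\Phi^\top B^{-1}\xi,\qquad\|\Phi^\top B^{-1}\|\le1.$$
By Lemma A.4(1) again, w.h.p. this function has absolute value at most $L^7\eta\,(v_R+v_W)$. Now apply (8). ∎

**Theorem B.8.** *Let $\epsilon\in(0,1)$ and $\eta=\epsilon/L^{12}$. Let $m\ge\mathrm{rig}(\eta)$ be an integer; by Lemma A.2, any $m\ge2s^*(\eta/3)$ qualifies. There is a quantum algorithm that makes $\widetilde O(\sqrt{nm})$ queries and, with probability at least $1-\delta$, outputs an $\epsilon$-coreset of $A$ with at most $3Lm$ points.*

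*Proof.* We analyze Algorithm 1.

*Correctness.* For large $C_0$, with probability at least $1-\delta$, all primitives succeed and Lemmas B.2 and B.7 hold in every round. Then $|P''|\ge0.64|P|$, so the algorithm reaches its stopping condition within $L$ rounds. This gives the size bound.

Lemma B.7 applies to $\widehat z'$ with the roles of $R$ and $R'$ exchanged, so all weights are nonnegative. Average the two estimates and multiply by $\widehat N/m$. The points output in one round have total weighted cost
$$\widehat N\big(\mu_{P''}\pm O(L^{10}\eta)\mu_P\big)=v_{P''}\pm O(L^{10}\eta)\,v_A.$$
The sets $P''$ and the final set $P$ partition $[n]$. The total error is therefore $O(L^{11}\eta)v_A\le\epsilon v_A$.

*Queries.* Membership in each set is a known function of the point $a_i$, so it costs $O(1)$ queries. Every set that we sample from has at least $m/2$ elements. A round uses $\widetilde O(m)$ preparations for its classical samples, and $\widetilde O(m)$ more in Lemma B.6. Each costs $\widetilde O(\sqrt{n/m})$ queries. The search costs $\widetilde O(\sqrt{nm})$ queries, and so does the counting, because $1/\eta\le m$. ∎

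### B.6 Running Time with a Sensitivity Oracle

Assume the hypotheses of [SWZ25, Theorem 1.1]. Let $s$ be its sample size at accuracy $\epsilon$, let $s_0=\widetilde O(SD)$ be its sample size at constant accuracy, and let $\mathcal T_{\rm sens}$ be the cost of one call to its sensitivity oracle. Its running time is $\widetilde O(\sqrt{ns})\,\mathcal T_{\rm sens}$, apart from oracle preparation.

Let $\mathcal T_{\rm loc}\ge1$ bound the cost of one evaluation of $\chi$, $B$ or $z(T)$. Each involves only $\widetilde O(m)$ points of $\mathbb R^d$. We allow quantum registers holding $m$ points, which is more workspace than [SWZ25] uses.

**Corollary B.9.** *Apart from the same oracle preparation, a $3\epsilon$-coreset can be found with probability $1-O(\delta)$ in expected time*
$$\widetilde O\big(\sqrt{n(s_0+m)}\big)\,\mathcal T_{\rm sens}+\mathrm{poly}(s,m,d,L)\,\mathcal T_{\rm loc}.$$

*Proof.* Run the algorithm of [SWZ25] up to its last sampling step. This takes expected time $\widetilde O(\sqrt{ns_0})\,\mathcal T_{\rm sens}$. It provides an oracle for probabilities $q_i$ of expected sum $O(s)$, such that independent sampling with any probabilities at least $q_i$ gives an $\epsilon$-coreset.

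Round each $\max\{q_i,1/n\}$ up to a power of two. Define the sample implicitly by a random string, simulated as in [AdW22, Claim 1]. The sample splits into $O(L)$ classes of equal weight.

List each class that has at most $m$ points. For a class of size $N>m$, estimate $N$ within a constant factor. Its uniform superposition can then be prepared with $\widetilde O(\sqrt{n/N})$ oracle calls. Run Algorithm 1 on the class, using this state in place of the uniform state on $[n]$. The run uses the state, and tests membership, $\widetilde O(\sqrt{Nm})$ times. So it makes $\widetilde O(\sqrt{nm})$ oracle calls, and all other work fits in the second term. Rescale each output by the weight of its class and take the union. ∎

## C Applications

If $\kappa(\gamma)\le K\gamma^{-c}$ for all $\gamma$ and some $c\ge1$, then $s^*(\epsilon)\le K\epsilon^{-c}$. For constant $c$, Theorem B.8 then gives $\widetilde O(\sqrt{nK}\,\epsilon^{-c/2})$ queries.

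As in [SWZ25], the *dimension* of $A$ is at most $D$ if, for all weights $u_i\ge0$, the ranges $\{i:u_i\,\mathrm{cost}(a_i,x)\le r\}$ have at most $t^D$ traces on every set of $t\ge2$ indices.

**Corollary C.1.** *Suppose every subset of $A$ has total sensitivity at most $S$, and $A$ has dimension at most $D$. Then $\widetilde O(\sqrt{nSD}/\epsilon)$ queries suffice. For constant $D\ge2$, so do $\widetilde O(\sqrt n\,(S/\epsilon)^{D/(D+1)})$ queries.*

*Proof.* The analysis uses (1) only for lists of input points, and rigid lists have no repetitions. By the proof of Lemma A.2, it is enough to bound coreset sizes for subsets $J$ of $A$. Sensitivity sampling gives size $\widetilde O(SD/\gamma^2)$ [SWZ25, Appendix C], which proves the first claim.

For the second, drop the null points of $J$. Let $s_i$ be the sensitivities in $J$, with sum $S_J\le S$. Under the distribution $s_i/S_J$, the function
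$$f_x(i)=\frac{v_{a_i}(x)}{s_i\,v_J(x)}$$
takes values in $[0,1]$ and has mean $1/S_J$, whenever $v_J(x)>0$. Its sublevel sets are ranges for the weights $u_i=1/s_i$.

By [MWW93], a range space with shatter function $O(t^D)$ admits a multiset of $\widetilde O(\alpha^{-2D/(D+1)})$ points that preserves the measure of every range within $\alpha$. Integrating over the threshold shows that it preserves the mean of every $f_x$ within $\alpha$. Taking $\alpha=\gamma/S$ gives a $\gamma$-coreset. ∎

**Corollary C.2.** *The remaining upper bounds in Table 1 hold.*

*Proof.* For spectral approximation, the cost is $\langle a,x\rangle^2$. We have $\kappa(\gamma)=O(d/\gamma^2)$ by [BSS12]. We also have $\kappa(\gamma)\le d(d+1)/2$ by Carathéodory's theorem applied to the matrices $aa^\top$. Since $\min\{d/\gamma,\gamma d^2\}\le d^{3/2}$,
$$s^*(\epsilon)=O\big(\min\{d\epsilon^{-2},\,d^{3/2}\epsilon^{-1}\}\big).$$

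For the other rows, use the following bounds on $\kappa(\gamma)$.

- For the cost $|\langle a,x\rangle|^p$ with $p>2$, it is $\widetilde O_p(d^{p/2}\gamma^{-2})$ [WY23].
- For Euclidean $(k,p)$-clustering, it is $\widetilde O_p(k^{(2p+2)/(p+2)}\gamma^{-2})$ [HLW24], in the form using only input points given in [SWZ25].
- For the $p$-th power of the distance to a $k$-dimensional subspace, it is $\widetilde O(k\gamma^{-4/p})$ when $1\le p<2$ and $\widetilde O_p(k^{p/2}\gamma^{-p})$ when $p>2$ [WY24]. ∎

Any sharper size bound can be substituted in the same way. See [LMW26] for recent work on the subspace sizes.

## D Lower Bound

Let $Q(n,\epsilon)$ be the number of queries needed to output an $\epsilon$-coreset, of any size, with probability $2/3$ on every input of length $n$. We use two known results.

- Distinguishing Hamming weight $t-1$ from $t$ on $N$ bits takes $\Omega(\sqrt{Nt})$ queries when $1\le t\le\lceil N/2\rceil$ [NW99].
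- If a partial function has bounded-error query complexity $q$, then computing $k$ independent copies with success probability $0.9^k$ takes $\Omega(kq)$ queries [LR13, Theorem 1.1].

**Theorem D.1.** *Suppose there are a null point and a $\gamma$-rigid list of length $k\le n$ with $\gamma\ge200\epsilon$. Then*
$$Q(n,\epsilon)=\Omega\big(\min\{n,\sqrt{nk\gamma/\epsilon}\}\big).$$

*Proof.* Let $J=(b_1,\dots,b_k)$ be the list. Put $N=\lfloor n/k\rfloor$ and $t=\min\{\lfloor\gamma/(200\epsilon)\rfloor,\lceil N/2\rceil\}$.

Consider inputs with $k$ blocks of $N$ positions. Block $j$ holds $t-1+u_j$ copies of $b_j$ in unknown positions, where $u\in\{0,1\}^k$. All other entries are null. The total cost is $F_u=\sum_j(t-1+u_j)v_{b_j}\le t\,v_J$.

Given a valid coreset with cost function $\widehat F$, choose any $u'\in\{0,1\}^k$ with $|\widehat F-F_{u'}|\le\epsilon F_{u'}$. This needs no queries. Rigidity gives
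$$\frac\gamma k\|u-u'\|_1\le\|F_u-F_{u'}\|_J\le2\epsilon t\le\frac\gamma{100}.$$
So $u'$ differs from $u$ in at most $k/100$ places.

If $k<100$, then $u'=u$, and the counting bound gives $\Omega(k\sqrt{Nt})$ queries. Otherwise, guess the set of errors uniformly among the at most $1.06^k$ sets of size at most $k/100$. This recovers $u$ with probability at least $\frac23\cdot1.06^{-k}\ge0.9^k$. The direct product theorem again gives $\Omega(k\sqrt{Nt})$ queries. Substitute $t$ and use $kN\ge n/2$. ∎

**Theorem D.2.** *Take $\delta=1/3$ and $\Lambda=200L^{12}$. For every cost function with a null point and every $\epsilon<1/\Lambda$,*
$$\widetilde\Omega\Big(\min\big\{n,\sqrt{n\,s^*(\Lambda\epsilon)}\big\}\Big)\le Q(n,\epsilon)\le\widetilde O\Big(\min\big\{n,\sqrt{n\,s^*(\epsilon/\Lambda)}\big\}\Big).$$

*Proof.* The upper bound is Theorem B.8. For the lower bound, let $\Lambda\epsilon\le\gamma<1$ and $\eta=\gamma/L^{12}\ge200\epsilon$. The size bound of Theorem B.8 applies to every list of at most $n$ points, after padding with null points. Together with the monotonicity of $\eta\,\mathrm{rig}(\eta)$, it gives
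$$\kappa(\gamma)\le O(L)\,\mathrm{rig}(\eta)\le O(L)\,\frac{\Lambda\epsilon}\gamma\,\mathrm{rig}(200\epsilon).$$
Hence $s^*(\Lambda\epsilon)\le O(L)\,\mathrm{rig}(200\epsilon)$. Apply Theorem D.1 to a list that nearly attains $\mathrm{rig}(200\epsilon)$. ∎

Both examples below use *disjoint copies* of a rigid list. This means that each copy is witnessed by elements $x$ at which the other copies cost zero. A concatenation of disjoint $\gamma$-rigid copies is $\gamma$-rigid, because some copy carries at least its share of $\|z\|_1$.

**Corollary D.3** (Spectral approximation). *Let $d\ge2$, $\epsilon\le1/400$, and $n\ge m_0:=\min\{d\epsilon^{-2},d^{3/2}\epsilon^{-1}\}$. For the cost $\langle a,x\rangle^2$ on any domain containing $\{0,1\}^d$, we have $Q(n,\epsilon)=\widetilde\Theta(\sqrt{nm_0})$.*

*Proof.* The upper bound is Corollary C.2. Let $r=\lfloor\min\{d/2,(400\epsilon)^{-2}\}\rfloor$, and take the $r^2$ points $e_i+e_{r+j}$ with $i,j\in[r]$.

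View the coefficients $z$ as an $r\times r$ matrix $Z$ with top unit singular vectors $u,w$. At $x=(u,\pm w)$ the total cost is at most $4r$. The two values of $\sum_{i,j}Z_{ij}(u_i\pm w_j)^2$ differ by $4\|Z\|$, so one has absolute value at least $2\|Z\|\ge2\|z\|_1/r^{3/2}$. The list is therefore $\gamma$-rigid with $\gamma=1/(2\sqrt r)\ge200\epsilon$.

Take $\lfloor d/(2r)\rfloor$ copies on disjoint coordinates. The resulting length is $k=\Theta(dr)$, and $k\le dr\le m_0\le n$. Since $k\gamma/\epsilon=\Theta(m_0)$, Theorem D.1 completes the proof. ∎

**Corollary D.4** (Generic sensitivity sampling). *Let $S,D\ge1$ be integers, $\epsilon\le1/600$, and $n\ge SD/\epsilon^2$. There is a cost function with total sensitivity at most $3S$ and dimension $O(\log S+D\log(1/\epsilon))$ for which $Q(n,\epsilon)=\Omega(\sqrt{nSD}/\epsilon)$.*

*Proof.* Let $r$ be the largest power of two that is at most $(600\epsilon)^{-2}$, and let $H$ be an $r\times r$ Hadamard matrix. Take points $(l,a)\in[D]\times[r]$ and elements $x=(\sigma,c)\in\{\pm1\}^D\times[r]^D$, with cost $2+\sigma_lH_{c_l,a}$.

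For coefficients $z=(z^{(1)},\dots,z^{(D)})$, comparing $\sigma$ with $-\sigma$ shows that at some $x$ the combination has absolute value at least
$$\sum_l\|Hz^{(l)}\|_\infty\ge\sum_l\|z^{(l)}\|_2\ge\|z\|_1/\sqrt r.$$
The total cost is at most $3Dr$, so these points are $1/(3\sqrt r)$-rigid.

Take $S$ disjoint copies and add a null point. Costs within a copy lie in $[1,3]$, so every list has total sensitivity at most $3S$. There are at most $(t+1)|X|$ ranges on $t$ points and $|X|=S(2r)^D$, which bounds the dimension. Apply Theorem D.1 with $k=SDr$. ∎

Thus no bound in terms of $S$ and the dimension alone can improve polynomially on $\sqrt{nSD}/\epsilon$ once the dimension exceeds a constant multiple of $\log(S/\epsilon)$. In that range an improvement needs a finer parameter, and Theorem D.2 identifies it.
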